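# TAUTOLOGICAL CYCLES ON THE GENERIC JACOBIAN MODULO FAMILIES PARAMETRIZED BY THE CURVE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polishchuk conjectured that his relations between the tautological classes on the Jacobian $J$ of a generic curve $C$ are the only ones modulo algebraic equivalence. We prove that they are the only ones modulo all families of cycles parametrized by $C$, by $J$, or by their powers. The families are arbitrary, and there is no restriction on genus, codimension, Beauville level or characteristic. In particular we determine the image of the tautological ring in $\mathrm{CH}(J)/\mathrm{Pic}^0(J)\cdot \mathrm{CH}(J)$, and the quotient of Moonen's big tautological ring by the ideal generated by $\mathrm{Pic}^0(J)$. The proof identifies the dual of Polishchuk's ring with a space of invariant jet differentials, and realizes these by trees of elliptic curves. The conjecture for arbitrary parameter curves remains open.

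## Introduction

**0.1.** Consider a curve $C$ of genus $g\geq 2$, embedded in its Jacobian $J$. Let $p_n\in \mathrm{CH}^n(J)$ be the components of the Fourier transform of $[C]$. By Beauville [1] they generate the tautological ring modulo algebraic equivalence. Polishchuk [14] constructed an ideal $I$ in $R=\mathbb Q[x_1,x_2,\ldots]$ whose elements are relations between the $p_n$ for every curve of genus $g$. He conjectured that for a generic curve the ring $\mathcal R=R/I$ injects into the Chow ring modulo algebraic equivalence. Moonen [13] analysed the structure of $\mathcal R$. He also introduced a big tautological ring, in which special divisors give further relations.

To show that a cycle is not algebraically trivial one has to control families of cycles about which nothing is known. We do this for all families parametrized by the curve itself. Call a class *$C$-trivial* if it is a sum of classes $\Gamma_*(P-Q)$, with $\Gamma\in \mathrm{CH}(C\times J)$ and $P,Q\in C$. Let $A_C(J)$ be the quotient of $\mathrm{CH}(J)$ by these classes. The resulting equivalence relation is the finest adequate one for which the $p_n$ do not depend on the base point of the embedding.

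**Theorem.** *Let $C$ be a generic curve of genus $g\geq 2$ over an algebraically closed field of any characteristic. Then $x_n\mapsto p_n$ induces an injective homomorphism $\mathcal R\to A_C(J)$.*

The proof has three parts.

(1) We show that the dual of $\mathcal R$ is the space of polynomials of weight $g$ in the derivatives of a parametrized plane curve that are invariant under reparametrization. These are the invariant jet differentials of Demailly [5]. See Prop. 2.2.

(2) To each monomial in these derivatives we attach a family of trees of elliptic curves. This turns an invariant $\Phi$ into a linear form on the *whole* Chow group of the generic Jacobian. See 3.3–3.5.

(3) We prove that this form vanishes on $C$-trivial classes. The difficulty is that $\Gamma$ is defined only over an uncontrolled ramified cover of the moduli space. We keep the point $P-Q\in J$ as an extra coordinate and take a trace. This gives a cycle on $J^3$ over the moduli space itself, with a condition on its support. Monodromy in genus two imposes Plücker and Jacobi identities on its periods (Prop. 3.7). These identities and the support condition force the vanishing, by an algebraic identity satisfied by invariants (Prop. 2.5).

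**0.2. Remark.** The theorem falls short of Polishchuk's conjecture, because it does not cover parameter curves whose Jacobian has isogeny factors other than $J$. See 4.5.

Modulo algebraic equivalence, the results we know of for the generic complex curve concern individual generators. Ceresa [2] proved that $p_2\neq0$ for $g\geq3$, Fakhruddin [7] that $p_3\neq 0$ for $g\geq 11$, and Voisin [17] that $p_{n+1}\neq0$ for $g>n(n+3)/2$. Voisin's work builds on that of Ikeda [9], who used a finer equivalence relation.

Specializing to curves of compact type is an idea of Ceresa and Fakhruddin. Yin [18] combined it with a coniveau argument, in all characteristics, to treat the Faber–Pandharipande cycle. Drakengren [6] has extended this to certain $0$-cycles on $C^n$ for $g\geq 2n$. Lemmas 3.1 and 3.4(i) follow that method. Our chains of elliptic curves are algebraic counterparts of the abelian cycles of bounding pair maps studied by Church and Farb [3] and by Lindell [12].

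**0.3. Notation and conventions.** All Chow groups have $\mathbb Q$-coefficients. For smooth Deligne–Mumford stacks we use [16]. The field $k$ is $\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$. A curve over an extension of $k$ is *generic* if it maps to the generic point of $M_g$ over $k$. Thus a very general complex curve is generic. Cohomology is étale cohomology with coefficients in $\overline{\mathbb Q}_l$, where $l$ is invertible in $k$, and Tate twists are trivialized.

## 1. The Chow ring modulo $C$-equivalence

**1.1.** Let $C$ be a smooth projective curve of genus $g\geq2$ over an algebraically closed field. Fix $x_0\in C$ and let $\iota\colon C\to J$ be the corresponding embedding. With $\theta$ the symmetric theta class and $m$ the group law, put
$$\ell=\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta-m^*\theta ,\qquad \mathcal F(z)=\mathrm{pr}_{2,*}(e^\ell\cdot \mathrm{pr}_1^*z).$$
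Write $p_n$ and $q_n$ for the codimension $n$ components of $\mathcal F[C]$ and $\mathcal F(\theta\cdot[C])$. For $n\geq1$ the class $q_n$ is a linear combination of $n$th powers of elements of $\mathrm{Pic}^0(J)$.

Give $x_n\in R$ degree $n$. The operator
$$\mathcal D=-g\,\partial_{x_1}+\tfrac12\sum_{a,b\geq1}\binom{a+b}{a}x_{a+b-1}\,\partial_{x_a}\partial_{x_b}$$
has degree $-1$. By definition, $I$ is the smallest $\mathcal D$-stable subspace containing all monomials of degree $\geq g$ other than $x_1^g$. Polishchuk [14] proves that $I$ is an ideal and that $I=\bigcap_n\mathcal D^n(R)$. For $n>g$ the operator $\mathcal D^n$ kills everything of degree $\leq g$. Hence
$$I=\mathcal D^n(R)=\mathcal D^n(R^{>g})\qquad\text{for all } n>g. \tag{1}$$

**1.2.** For a smooth projective variety $X$, the $C$-trivial classes are the sums of classes $\Gamma_*(P-Q)$ with $\Gamma\in \mathrm{CH}(C\times X)$. They are algebraically trivial, and every correspondence preserves them. So they form an ideal and define an adequate equivalence relation.

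Any $0$-cycle of degree zero on $C^n$ is $C$-trivial, as one sees by changing one coordinate at a time. The same then holds on every smooth projective variety $T$ onto which some $C^n$ maps, such as a power of $J$. So any two members of a family of cycles over such a $T$ are $C$-equivalent. In particular the following classes on $J$ are $C$-trivial:

- all elements of $\mathrm{Pic}^0(J)\cdot \mathrm{CH}(J)$;
- all differences $t_a^*z-z$, where $t_a$ is a translation.

Thus the $p_n\in A_C(J)$ do not depend on $x_0$. Conversely, $\iota^*q_1$ is a non-zero multiple of $K_C-(2g-2)x_0$. So any adequate relation for which $[C]$ is independent of $x_0$ identifies all points of $C$.

**1.3. Lemma.** *If $f\in I$, then $f(p_1,p_2,\ldots)$ lies in the ideal generated by the $q_n$, $n\geq1$, in the subring generated by all $p_n$ and $q_n$. In particular it is $C$-trivial.*

*Proof.* By [15], Thm. 0.2 (see also [13], §4), there is a differential operator on the polynomial ring $\mathbb Q[p_1,p_2,\ldots,q_1,q_2,\ldots]$ that preserves the relations holding in $\mathrm{CH}(J)$. Its explicit form shows that it preserves the ideal $(q_1,q_2,\ldots)$ and induces $\mathcal D$ on the quotient. Polynomials of degree $>g$ are relations, so the lemma follows from (1). ∎

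## 2. The ring $\mathcal R$ and invariant jet differentials

**2.1.** Let $\mathsf A=\mathbb Q[X_m,Y_m;\ m\geq1]$, with $X_m$ and $Y_m$ of weight $m$. We think of the variables as the derivatives at $t=0$ of a plane curve $(x(t),y(t))$. Define derivations $\partial$ and $L_i$, for $i\geq1$, by
$$\partial Z_m=Z_{m+1},\qquad L_iZ_m=\binom mi Z_{m+1-i}\qquad(Z=X,Y),$$
where $L_iZ_m=0$ for $i>m$. Then $L_i$ is the action of the vector field $(t^i/i!)\,d/dt$, and $L_1$ is multiplication by the weight. We call $\Phi$ *invariant* if $L_i\Phi=0$ for all $i\geq2$. Let $\mathsf E_g\subset\mathsf A$ be the space of invariants of weight $g$.

For $\Phi\in\mathsf A$ define a linear form $\lambda_\Phi$ on $R$ by
$$\lambda_\Phi\Bigl(\exp\sum_m t_mx_m\Bigr)=\Phi\big|_{X_1=1,\ X_2=X_3=\cdots=0,\ Y_m=t_m}. \tag{2}$$

**2.2. Proposition.** *The map $\Phi\mapsto\lambda_\Phi$ is an isomorphism from $\mathsf E_g$ onto the dual of $\mathcal R$.*

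*Proof.* In $\mathsf A[X_1^{-1}]$ put $T_1=Y_1/X_1$ and $T_{m+1}=X_1^{-1}\partial T_m$, so that $T_m$ is $d^my/dx^m$. We have $[L_1,\partial]=\partial$ and $[L_i,\partial]=L_{i-1}$ for $i\geq2$. By induction, $T_m$ is invariant of weight $0$. Moreover
$$\mathsf A[X_1^{-1}]=\mathbb Q[X_1^{\pm1},X_2,X_3,\ldots,T_1,T_2,\ldots].$$
In these coordinates, $L_m$ acts as $X_1\,\partial/\partial X_m$ on elements that do not involve $X_{m+1},X_{m+2},\ldots$. It follows that the invariants of weight $g$ in $\mathsf A[X_1^{-1}]$ are exactly the elements
$$\Phi=X_1^g\,\phi(T_1,T_2,\ldots),\qquad \phi \text{ a polynomial}.$$
For such $\Phi$, the right side of (2) is $\phi(t_1,t_2,\ldots)$. So (2) identifies these invariants with the linear forms on $R$ that vanish in high degree. We must show that $\Phi\in\mathsf A$ if and only if $\lambda_\Phi(I)=0$.

The derivation $e=\sum_m Y_m\,\partial/\partial X_m$ of $\mathsf A$ commutes with $\partial$. We have $eX_1=T_1X_1$ and $eT_1=-T_1^2$, and hence $eT_{m+1}=X_1^{-1}\partial(eT_m)-T_1T_{m+1}$. Induction gives
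$$eT_m=-\tfrac12\sum_{\substack{a,b\geq1\\ a+b=m+1}}\binom{a+b}{a}T_aT_b .$$
On the other hand, the polynomial attached to $\lambda_\Phi\circ\mathcal D$ is
$$-gt_1\phi+\tfrac12\sum_{a,b\geq 1}\binom{a+b}{a}t_at_b\,\frac{\partial\phi}{\partial t_{a+b-1}}.$$
Therefore $\lambda_\Phi\circ\mathcal D=-\lambda_{e\Phi}$. By (1), $\lambda_\Phi$ kills $I$ if and only if a power of $e$ kills $\Phi$.

This is the case if $\Phi\in\mathsf A$, since $e$ lowers the degree in the $X_m$. If $\Phi\notin\mathsf A$, write $\Phi=\Psi/X_1^n$ with $n\geq1$ and $X_1\nmid\Psi$. Then $e\Phi=(X_1e\Psi-nY_1\Psi)/X_1^{n+1}$ has a pole of order exactly $n+1$. So no power of $e$ kills $\Phi$. ∎

**2.3. Remark.** The proof also shows that the dual of $\mathcal R/(x_d,x_{d+1},\ldots)$ consists of the invariants that involve only derivatives of order $<d$. This describes the quotient of $\mathcal R$ by the relations coming from a $g^1_d$, which is the case of pencils in a question raised in the introduction of [13].

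**2.4.** We now add a third series of variables and put $\mathsf A^+=\mathsf A[U_1,U_2,\ldots]$. By a *symbol* we mean one of $X_m,Y_m,U_m$ with $m\geq0$. The symbols $X_0,Y_0,U_0$ are called *labels*; they are not elements of $\mathsf A^+$. If $F=Z_m$ is a symbol we write $F'=Z_{m+1}$. So $F\mapsto F'$ is a bijection from the symbols to the variables of $\mathsf A^+$.

Let $\mathsf D$ be the free $\mathsf A^+$-module with a basis element $dF$ for each symbol $F$, where $dZ_m$ has weight $m$. Extend $\partial$ to $\mathsf A^+$ and $\mathsf D$ by the Leibniz rule, with $\partial U_m=U_{m+1}$ and $\partial(dF)=dF'$. Put
$$\{F,G\}=F'\,dG-G'\,dF .$$
Then
$$\partial\{F,G\}=\{F',G\}+\{F,G'\}. \tag{3}$$

Let $\mathsf N\subset\mathsf D$ be the submodule generated by these brackets. The Koszul complex of the linear form $\epsilon\colon\mathsf D\to\mathsf A^+$, $dF\mapsto F'$, is exact in positive degrees. Hence $\mathsf N=\ker\epsilon$, and all $\mathsf A^+$-linear relations between the brackets follow from
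$$\{F,G\}=-\{G,F\},\qquad F'\{G,H\}+G'\{H,F\}+H'\{F,G\}=0. \tag{4}$$

Finally, let $\delta\colon\mathsf A\to\mathsf N$ be the weight-preserving derivation given by
$$\delta Z_m=\sum_{a=0}^{m-1}\partial^a\{U_0,Z_{m-1-a}\}\qquad (Z=X,Y). \tag{5}$$

**2.5. Proposition.** *If $\Phi\in\mathsf E_g$, then $\delta\Phi$ is an $\mathsf A^+$-linear combination of $\{U_0,X_0\}$, $\{U_0,Y_0\}$ and the elements $\partial^a\{X_0,Y_0\}$ with $a\geq0$.*

*Proof.* Let $\mathsf D_0\subset \mathsf D$ be the free $\mathsf A$-module on the $dX_m$ and $dY_m$, $m\geq0$. It contains the differential $d\Phi$. Define $\mathsf A$-linear maps $\tau\colon\mathsf D_0\to\mathsf D$ and $\sigma_i\colon\mathsf D_0\to\mathsf A$, for $i\geq 1$, by
$$\tau(dZ_m)=\sum_{i=1}^m\binom mi U_i\,dZ_{m-i},\qquad \sigma_i(dZ_m)=\binom mi Z_{m+1-i}.$$
Then $\epsilon\circ\tau=\sum_iU_i\sigma_i$ and $\sigma_i(d\Phi)=L_i\Phi$.

Expanding (5) by means of (3) gives $\delta Z_m=\sum_{i=1}^m\binom mi\{U_{i-1},Z_{m-i}\}$. Since $\Phi$ is invariant of weight $g$, we get
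$$\delta\Phi=\tau(d\Phi)-\sum_{i\geq1}(L_i\Phi)\,dU_{i-1}=\tau(d\Phi)-g\,\Phi\,dU_0. \tag{6}$$

Put $\mu=\{X_0,Y_0\}$, so that
$$\partial^a\mu=\sum_{m=0}^a\binom am\bigl(X_{a-m+1}\,dY_m-Y_{a-m+1}\,dX_m\bigr).$$
The identity $\binom am\binom mi=\binom ai\binom{a-i}{m-i}$ gives
$$\tau(\partial^a\mu)=\sum_{i=1}^a\binom ai U_i\,\partial^{a-i}\mu. \tag{7}$$
The right side is killed by $\epsilon$. Hence $\sigma_i(\partial^a\mu)=0$ for all $i$ and $a$.

Suppose $\Theta\in\mathsf D_0$ is killed by all $\sigma_i$ with $i\geq2$, and involves only the $dZ_j$ with $j\leq m$, where $m\geq2$. Let $b\,dX_m+c\,dY_m$ be its top part. Then $0=\sigma_m\Theta=bX_1+cY_1$, so $(b,c)=\Psi\cdot(-Y_1,X_1)$ for some $\Psi\in\mathsf A$. The element $\Theta-\Psi\,\partial^m\mu$ has the same property and involves only indices $<m$. Starting from $d\Phi$ and repeating this step, we obtain
$$d\Phi=\sum_{a\geq2}\Psi_a\,\partial^a\mu+b_1\,dX_1+c_1\,dY_1+b_0\,dX_0+c_0\,dY_0$$
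with coefficients in $\mathsf A$. Applying $\sigma_1$ gives $g\Phi=b_1X_1+c_1Y_1$. So (6) becomes
$$\delta\Phi=\sum_{a\geq 2}\Psi_a\,\tau(\partial^a\mu)+b_1\{U_0,X_0\}+c_1\{U_0,Y_0\},$$
and (7) finishes the proof. ∎

**2.6. Example.** For $g=3$ the class $x_2$ is detected by $\Phi=X_1Y_2-X_2Y_1$. In this case
$$\delta\Phi=2U_1\,\partial\mu+U_2\,\mu+3Y_2\{U_0,X_0\}-3X_2\{U_0,Y_0\}.$$

## 3. Trees of elliptic curves

**3.1. Lemma.** *There are an elliptic curve $E$ over $k$ and a non-zero class $\eta\in H^1(E)$ with the following property. Let $V$ be a smooth projective variety, $f\colon V\to E^n$ a morphism, and $S\subset V$ a subvariety with $\dim f(S)<n$. Then*
$$\int_S f^*(\eta\boxtimes\cdots\boxtimes\eta)\cdot\gamma=0\qquad\text{for all }\gamma\in H^*(V).$$

*Proof.* Using alterations [11] of $f(S)$ and $S$, it suffices to show that $\eta^{\boxtimes n}$ pulls back to zero on every smooth projective variety $S'$ of dimension $<n$. In characteristic zero, identify the coefficient field with $\mathbb C$ and take for $\eta$ the class of a holomorphic $1$-form.

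In characteristic $p$, take $E$ ordinary and let $\eta$ be an eigenvector of Frobenius. Choose a field of definition $\mathbb F_q$ for all the data. The eigenvalue $\alpha$ on $\eta$ is a unit at some prime above $p$, so $\alpha^n/q$ is not an algebraic integer. But by hard Lefschetz, every eigenvalue on $H^n(S')$ is $q$ times an algebraic integer. ∎

Fix such a pair $(E,\eta)$, and choose $\omega\in H^1(E)$ with $\int_E\eta\omega=1$.

**3.2.** Let $\mathcal M=\mathcal M^{\mathrm{ct}}_{g,1}$ be the stack over $k$ of stable pointed curves of compact type. It is smooth and irreducible, with generic point $\mathrm{Spec}(K)$. Let $\mathcal J\to\mathcal M$ be the Jacobian, an abelian scheme. We denote the three factors of the fibre product $\mathcal J^3$ by $J$, $J'$, $J''$, and we write $\pi\colon\mathcal J^3\to\mathcal J$ for the first projection.

We define *branches* recursively. A branch is an expression $(F)$ or $(F,G)$, in which each of the *inputs* $F,G$ is a label or a branch. Each pair of parentheses is called a *vertex*. A *forest* is a non-empty unordered product of branches, and its *genus* is the number of its vertices.

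For $m\geq 1$ we regard the symbol $Z_m$ as the branch $(Z_{m-1})$, a chain of $m$ vertices. So a monomial of weight $g$ in $\mathsf A^+$ is a forest of genus $g$. We write $\partial^a(F,G)$ for the branch $(F,G)$ enclosed in $a$ further pairs of parentheses.

A forest $\mathsf f$ of genus $g$ determines a family of curves, as follows. For a vertex $v$, let $n_v\leq2$ be the number of its inputs that are branches. Let $B_v$ be the fibre of $\overline{\mathcal M}_{1,1+n_v}\to\overline{\mathcal M}_{1,1}$ over $(E,0)$. It is a point, or $E$, or the blow-up of $E^2$ at the origin. It parametrizes a copy $E_v$ of $E$ with a marked point at the origin, called the *root*, and with one moving point for each input that is a branch. The usual rational components appear when points collide.

Glue each moving point to the root of the outermost vertex of the corresponding input. If $\mathsf f$ is a product of $s\geq2$ branches, glue the $s$ remaining roots to a fixed stable $(s+1)$-pointed curve of genus zero, whose last marked point is $x_0$. If $s=1$, the remaining root is $x_0$. We obtain a morphism
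$$B=\prod_vB_v\longrightarrow\mathcal M ,$$
and $\mathcal J$ pulls back to $B\times\prod_vE_v$. The positions of the moving points give a birational morphism $B\to E^n$, where $n=\sum n_v$.

**3.3.** Write $\eta_v,\omega_v$ for the classes on $J$ that come from $E_v$. Write $\eta'_v,\omega'_v$ and $\eta''_v,\omega''_v$ for the same classes on $J'$ and $J''$. If $F$ is a branch that occurs as an input, let $\beta_F\in H^1(B)$ be the pull-back of $\eta$ under the position of its moving point.

To each input $F$ of $v$ we attach an odd operator $\eta_v(F)$ on the exterior algebra on these classes:

| $F$ | $\eta_v(F)$ |
|---|---|
| $X_0$ | left multiplication by $\eta_v$ |
| $Y_0$ | the contraction $\partial/\partial\omega_v$ |
| $U_0$ | left multiplication by $\eta''_v$ |
| a branch | left multiplication by $\beta_F$ |

These operators anticommute. Put
$$\alpha_v=\eta_v(F)\,\omega_v\quad\text{if } v=(F),\qquad\qquad \alpha_v=\eta_v(F)\,\eta_v(G)\,\omega_v\omega'_v\quad\text{if } v=(F,G).$$
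These classes have even degree. For $W\in \mathrm{CH}(\mathcal J^3)$ define
$$\langle W,\mathsf f\rangle=\int_{B\times E^{3g}}\mathrm{cl}(W_B)\cdot\prod_v\alpha_v .$$
This number does not depend on the chosen curve of genus zero, because $\overline M_{0,s+1}$ is connected. Note that $\prod_v\alpha_v$ is divisible by the product $\beta$ of all $n$ classes $\beta_F$.

If $\mathsf f$ is a monomial in $\mathsf A$, the $\alpha_v$ come from $B\times J$. For $z\in \mathrm{CH}(\mathcal J)$ we can then define $\langle z,\mathsf f\rangle$ by the same formula on $B\times E^g$, and we have $\langle \pi_*W,\mathsf f\rangle=\langle W,\mathsf f\rangle$. By linearity we get $\langle z,\Phi\rangle$ for every $\Phi\in\mathsf A$ of weight $g$.

We call $W$ *vertical* if its restriction to the generic fibre $J_K^3$ is represented by a cycle whose support has finite image in $J'_K$.

**3.4. Lemma.** (i) *The number $\langle z,\Phi\rangle$ depends only on the restriction of $z$ to $J_K$.*

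(ii) *If $W$ is vertical, then $\int \mathrm{cl}(W_B)\cdot\gamma=0$ for every class $\gamma$ that is divisible by $\beta\,\eta'_v$ for some $v$.*

*Proof.* We claim that if a class is zero, or vertical, over $K$, then it is zero, respectively vertical, over $k(B)$. Choose a connected étale chart $S\to\mathcal M$ and a finite extension $\kappa$ of $k(B)$ such that $\mathrm{Spec}(\kappa)\to\mathcal M$ lifts to $S$. Let $\mathcal O$ be the local ring of $S$ at the image point, and $u_1,\ldots,u_c$ a regular system of parameters. Let $K_i$ be the fraction field of $\mathcal O/(u_1,\ldots,u_i)$.

Then $K_0$ is an extension of $K$, and $K_{i+1}$ is the residue field of a discrete valuation ring of $K_i$. The restriction of our class over $K_{i+1}$ is the specialization of its restriction over $K_i$; see [8], §20.3. Specialization preserves the zero class. It also preserves verticality, since the closure of a finite subset of the generic fibre of $J'$ is finite over the valuation ring. Now extend scalars from $K_c$ to $\kappa$ and push forward to $k(B)$. This proves the claim.

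If $z_K=0$, it follows that $z_B$ is represented by a cycle that does not dominate $B$. Lemma 3.1, applied to $\beta$, gives (i).

If $W$ is vertical, $W_B$ is represented by a cycle each of whose components either does not dominate $B$ or has an image of dimension $n$ in $B\times J'$. Apply Lemma 3.1 to $\beta$ in the first case and to $\beta\eta'_v$ in the second. ∎

So $\langle z,\Phi\rangle$ is defined for all $z\in \mathrm{CH}(J_K)$. We first compute it on tautological classes.

**3.5. Lemma.** *For $f\in R$ and $\Phi\in\mathsf A$ of weight $g$ we have $\langle f(-p_1,-p_2,\ldots),\Phi\rangle=\lambda_\Phi(f)$.*

*Proof.* We may assume that $\Phi$ is a monomial, so that the forest is a union of chains. Write $u<v$ if $u$ lies strictly between $x_0$ and $v$.

The Abel–Jacobi map extends over $\mathcal M$, and hence so do the $p_m$. Over $B$ this map contracts the rational components. On $E_v$ its $v$-coordinate is the identity. Its $u$-coordinate for $u<v$ is the position of the moving point on $E_u$, and its other coordinates are zero. Hence in cohomology
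$$\mathcal F[C]=-\sum_v\eta_v\omega_v\cdot\exp\Bigl(\sum_{u<v}\ell_u\Bigr),$$
where $\ell_u$ is the pull-back of the class $\ell$ on $E\times E$ under the pair (moving point on $E_u$, $u$-coordinate of $J$). This gives
$$\exp\Bigl(-\sum_mt_mp_m\Bigr)=\prod_v\Bigl(1+\eta_v\omega_v\sum_m\frac{t_m}{(m-1)!}\Bigl(\sum_{u<v}\ell_u\Bigr)^{m-1}\Bigr).$$

We have $\alpha_v=\eta_v\omega_v$ if $v=(X_0)$, and $\alpha_v=1$ if $v=(Y_0)$. At every other vertex $u=(F)$ we have $\alpha_u=\beta_F\omega_u$, and $\int_{E\times E}\ell_u\alpha_u=1$.

Count degrees in each factor $E_v$ of $J$. A term of the product contributes only if it uses $\eta_v\omega_v$ exactly for the vertices $v=(Y_0)$, and uses each $\ell_u$ exactly once. The factor $\ell_u$ must then be supplied by the last vertex of its chain. So a chain $Y_m$ contributes $t_m$, a chain $X_1$ contributes $1$, and a chain $X_m$ with $m\geq2$ contributes $0$. This is (2). ∎

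Next we compare different forests. Let $(h,r)$ be $(1,1)$, $(2,0)$ or $(2,1)$, and let $m\geq0$. Consider a morphism $\mathcal M^{\mathrm{ct}}_{h,r+m}\times B'\to\mathcal M$ given by attaching, at the marked points, families of trees of rational curves and copies of $E$ over a smooth projective variety $B'$. One of the marked points may instead be $x_0$.

For a $k$-point $\Sigma$ of $\mathcal M^{\mathrm{ct}}_{h,r}$, let $\Sigma[m]$ be the fibre of $\mathcal M^{\mathrm{ct}}_{h,r+m}$ over it. The $m$ maps $\Sigma[m]\to\Sigma$ and the three factors of $J(\Sigma)^3$ give a homomorphism
$$\textstyle\bigwedge\bigl(H^1(\Sigma)^{\oplus(m+3)}\bigr)\longrightarrow H^*\bigl(\Sigma[m]\times J(\Sigma)^3\bigr).$$

**3.6. Lemma.** *For $W\in \mathrm{CH}(\mathcal J^3)$ and $\gamma'\in H^*(B'\times E^{3(g-h)})$, the linear form*
$$\gamma\longmapsto\int_{\Sigma[m]\times J(\Sigma)^3\times B'\times E^{3(g-h)}}\mathrm{cl}(W)\cdot\gamma\cdot\gamma'$$
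*on this exterior algebra is invariant under $\mathrm{Sp}(H^1(\Sigma))$.*

*Proof.* Let $\Sigma$ vary over a connected étale chart of $\mathcal M^{\mathrm{ct}}_{h,r}$. The spaces $H^1(\Sigma)$ form a local system. The varieties over which we integrate form a proper flat family, and $\mathrm{cl}(W)\gamma'$ is a class on its total space. The trace map commutes with base change ([10], Exp. XVIII, Thm. 2.9). So the linear form is a stalk of a morphism from a local system to the constant sheaf, and is therefore invariant under monodromy.

The moduli spaces with symplectic level $l^n$ structure are connected; see [4], §5, the case of genus one being classical. Hence the monodromy group is Zariski dense in the symplectic group. ∎

**3.7. Proposition.** *Let $W\in \mathrm{CH}(\mathcal J^3)$, and abbreviate $\langle W,\mathsf f\rangle$ to $\langle\mathsf f\rangle$. Let $F,G,H$ be symbols, $M$ a monomial in $\mathsf A^+$ (possibly $1$), and $a\geq0$. Whenever the forests involved have genus $g$, we have:*

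(a) $\langle M\cdot\partial^a(F,G)\rangle=-\langle M\cdot\partial^a(G,F)\rangle$;

(b) $\langle MF'\cdot(G,H)\rangle+\langle MG'\cdot(H,F)\rangle+\langle MH'\cdot(F,G)\rangle=0$;

(c) $\langle M\cdot\partial^{a+1}(F,G)\rangle=\langle M\cdot\partial^a(F',G)\rangle+\langle M\cdot\partial^a(F,G')\rangle$;

(d) $\langle M\cdot\partial^a(F,G)\rangle=0$, *if $W$ is vertical and $F,G$ are labels.*

*Proof.* Part (a) holds because the operators anticommute.

In (d), the vertex $v=(F,G)$ is an elliptic tail, and $\alpha_v$ is divisible by $\omega'_v$. Apply Lemma 3.6 with $(h,r)=(1,1)$ and $m=0$, using an element of $\mathrm{SL}_2$ that sends $\omega$ to $\eta$. This replaces $\alpha_v$ by a class divisible by $\eta'_v$ and leaves the other vertices unchanged. The integral then vanishes by Lemma 3.4(ii).

For (b) and (c) we use Lemma 3.6 in genus two. Let $\Sigma$ have elliptic components $E_1$ and $E_2$, with their origins at the nodes. By an *entry* we mean a label or one of the $m$ moving points. For an entry $F$ and $i=1,2$, define $\eta_i(F)$ as in 3.3. For a moving point this is multiplication by the pull-back of $\eta_i\in H^1(\Sigma)$. In every case, $\eta_i(F)$ is the value at $\eta_i$ of an $\mathrm{Sp}_4$-equivariant linear map from $H^1(\Sigma)$ to operators. For $Y_0$ that map is contraction by means of the intersection form. Put
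$$[F\,|\,G,H]=\eta_1(F)\,\eta_2(G)\,\eta_2(H)\,\omega_1\omega_2\omega'_2 .$$
This is the product of $\eta_1(F)\omega_1$ and $\eta_2(G)\eta_2(H)\omega_2\omega_2'$.

Let $\xi\in\mathfrak{sp}_4$ be given by $\eta_2\mapsto\eta_1$, $\omega_1\mapsto-\omega_2$ and $\eta_1,\omega_2\mapsto0$. It kills $\omega_1\omega_2\omega'_2$. Hence
$$\xi\bigl(\eta_2(F)\eta_2(G)\eta_2(H)\,\omega_1\omega_2\omega'_2\bigr)=[F\,|\,G,H]+[G\,|\,H,F]+[H\,|\,F,G]. \tag{8}$$
So the linear form of Lemma 3.6 vanishes on the right side of (8).

The components of $\Sigma[m]$ correspond to the distributions of the moving points over the components of $\Sigma$, and all have multiplicity one. Suppose each moving point occurs exactly once among $F,G,H$. Then $[F\,|\,G,H]$ vanishes on all components but one: the one where $F$ lies on $E_1$ and $G,H$ lie on $E_2$, in so far as these entries are points.

(b) Take $r=1$. Let $\Sigma$ consist of $E_1$ and $E_2$ joined by a rational curve that carries the marked point. At this point attach a rational curve carrying $x_0$ and the branches of $M$. If $M=1$, let the marked point be $x_0$. For each of $F,G,H$ that is not a label, take a moving point and attach the corresponding chain there. Let $\gamma'$ be the product of the $\alpha_v$ over the attached vertices.

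The component just described parametrizes the family of the forest $MF'\cdot(G,H)$, for a suitable stable curve of genus zero. So the linear form takes the value $\langle MF'\cdot(G,H)\rangle$ on $[F\,|\,G,H]$. The same holds for the cyclic permutations, and (8) gives (b).

(c) Take $r=0$ and $\Sigma=E_1\cup E_2$. Take moving points for those of $F,G$ that are not labels, with their chains attached. Take one more moving point $P$. At $P$ attach the rest of the curve, which consists of the chain of length $a$, the curve of genus zero and the branches of $M$. If there is nothing to attach, let $P=x_0$. Define $\gamma'$ as before.

Each of the three forests in (c) has two vertices not yet accounted for. Call the one with a single input $E_1$, and the one with two inputs $E_2$. The root of the outer of these two vertices is $P$. Translate the outer curve so that its origin becomes the node $E_1\cap E_2$. This acts trivially on the Jacobian, and it identifies the parameter space of the two vertices with a component of $\Sigma[m]$.

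For $\partial(F,G)$ the outer curve is $E_1$, and the class $\beta_{(F,G)}$ becomes $-\eta_1(P)$. So the product of the two vertex classes becomes $-[P\,|\,F,G]$.

For $(F',G)$ the outer curve is $E_2$, and $\beta_{F'}$ becomes $-\eta_2(P)$. If $G$ is not a label, $\beta_G$ becomes $\eta_2(G)-\eta_2(P)$, and the second term drops out of the product. In either case we get $-[F\,|\,P,G]=[F\,|\,G,P]$. In the same way $(F,G')$ gives $-[G\,|\,F,P]=[G\,|\,P,F]$.

Now (c) follows from (8) for the entries $P,F,G$. ∎

## 4. Cycle relations on the generic Jacobian

From now on $\ell\in \mathrm{CH}^1(\mathcal J^3)$ denotes the class of 1.1 on the factors $J'\times J''$.

**4.1. Proposition.** *If $W$ is vertical and $\Phi\in\mathsf E_g$, then $\langle\pi_*(\ell\cdot W),\Phi\rangle=0$.*

*Proof.* Relations (4) present the module $\mathsf N$. So by Prop. 3.7(a) and (b) there is a linear form $\Lambda$ on the weight $g$ part of $\mathsf N$ such that
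$$\Lambda\bigl(M\,\partial^a\{F,G\}\bigr)=\langle W,\,M\cdot\partial^a(F,G)\rangle \tag{9}$$
for $a=0$. By (3) and Prop. 3.7(c), formula (9) then holds for all $a$.

Let $\mathsf f\in\mathsf A$ be a monomial of weight $g$. Over its parameter space $B$ we have
$$\mathrm{cl}(\ell)=-\sum_v\bigl(\eta'_v\omega''_v+\eta''_v\omega'_v\bigr).$$
By Lemma 3.4(ii), the terms $\eta'_v\omega''_v$ do not contribute to $\langle\ell\cdot W,\mathsf f\rangle$. For $v=(F)$ we have
$$\eta''_v\omega'_v\cdot\alpha_v=\eta_v(U_0)\,\eta_v(F)\,\omega_v\omega'_v ,$$
which is the class of the vertex $(U_0,F)$. Replacing $(F)$ by $(U_0,F)$ does not change the family of curves, since $U_0$ is a label. Making this replacement at the successive vertices of a chain $Z_m$ produces the branches $\partial^a(U_0,Z_{m-1-a})$ for $0\leq a<m$. So (5) and (9) give
$$\langle\ell\cdot W,\mathsf f\rangle=-\Lambda(\delta\mathsf f).$$

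By linearity, $\langle\pi_*(\ell\cdot W),\Phi\rangle=-\Lambda(\delta\Phi)$. By Prop. 2.5, $\delta\Phi$ is a linear combination of elements $M\,\partial^a\{F,G\}$ of weight $g$ in which $F$ and $G$ are labels. By Prop. 3.7(d), $\Lambda$ vanishes on these. ∎

**4.2. Proof of the Theorem.** The homomorphism exists by Lemma 1.3. Suppose that $f\in R$ and
$$f(p_1,p_2,\ldots)=\sum_i\Gamma_{i,*}(P_i-Q_i)$$
over an algebraically closed field $\Omega$. We may enlarge $\Omega$, and by 1.2 we may change the base point. So we can assume that $(C,x_0)$ is obtained by base change from the universal pointed curve over $K$. By spreading out and specializing, we can further assume that the $\Gamma_i$, $P_i$, $Q_i$ and the equality itself are defined over a finite extension $K'$ of $K$.

Choose $a_i\in J(K')$ such that the restriction of $\ell$ to $\{a_i\}\times C$ is $P_i-Q_i$. Push $\Gamma_i$ forward under $\iota\times\mathrm{id}$ to a class $\Gamma'_i$ on $J''\times J$. The projection formula gives
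$$\Gamma_{i,*}(P_i-Q_i)=\pi_*\bigl(\ell\cdot([a_i]\times\Gamma_i')\bigr),$$
where $[a_i]$ is placed in the factor $J'$.

Push $\sum_i[a_i]\times\Gamma'_i$ forward from $K'$ to $K$, divide by $[K':K]$, and take the closure in $\mathcal J^3$. We obtain a vertical class $W$ with
$$f(p_1,p_2,\ldots)=\pi_*(\ell\cdot W)\qquad\text{in } \mathrm{CH}(J_K).$$

Let $f^-(x)=f(-x)$. Lemma 3.4(i), Lemma 3.5 and Prop. 4.1 give $\lambda_\Phi(f^-)=0$ for all $\Phi\in\mathsf E_g$. The space $\mathsf E_g$ is stable under $Y_m\mapsto-Y_m$, so also $\lambda_\Phi(f)=0$ for all $\Phi\in\mathsf E_g$. By Prop. 2.2 this means that $f\in I$. ∎

**4.3. Corollary.** *Let $C$ be a generic curve of genus $g\geq2$ over an algebraically closed field.*

(i) *The subring of $\mathrm{CH}(J)/\mathrm{Pic}^0(J)\cdot \mathrm{CH}(J)$ generated by the $p_n$ is isomorphic to $\mathcal R$.*

(ii) *If $f\notin I$, then $f(p_1,p_2,\ldots)$ is not a sum of classes $t_a^*z-z$, and its pull-back to any extension of $J$ by a torus is non-zero.*

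(iii) *Let $\mathrm{Taut}(C)$ be the big tautological ring of [13], and let $\mathfrak a\subset \mathrm{Taut}(C)$ be the ideal generated by $\mathrm{Pic}^0(J)$. Then $\mathrm{Taut}(C)/\mathfrak a\cong\mathcal R$, and $\mathfrak a$ consists of all $C$-trivial classes in $\mathrm{Taut}(C)$.*

*Proof.* Parts (i) and (ii) follow from the Theorem, 1.2 and Lemma 1.3. For (ii), note that the Chow ring of an extension by a torus is the quotient of $\mathrm{CH}(J)$ by finitely many elements of $\mathrm{Pic}^0(J)$.

By [13], §4, the ring $\mathrm{Taut}(C)$ is generated by the $p_n$ and the components of the classes $\mathcal F[\iota(P)]$, $P\in C$. These classes are exponentials of elements of $\mathrm{Pic}^0(J)$. With Lemma 1.3 we get a surjection $\mathcal R\to \mathrm{Taut}(C)/\mathfrak a$. Its composition with the map to $A_C(J)$ is injective, which gives (iii). ∎

So on a generic curve, no identity in the big tautological ring becomes a new relation between the $p_n$ when the divisors in it are replaced by their degrees. This holds whatever linear systems are used to derive the identity.

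**4.4. Examples.** (a) The denominator of $T_n$ is $X_1^{2n-1}$. So $X_1^gT_n\in\mathsf E_g$ for $g\geq2n-1$, and in this range $p_n$ is not $C$-trivial on the generic curve. For $g<2n-1$ we have $x_n\in I$ by [14].

(b) In genus $8$, the class $p_3^2$ is detected by the invariant $X_1^8(3T_2T_4-5T_3^2)$. The corresponding form takes the values $3$ on $x_2x_4$ and $-10$ on $x_3^2$. This agrees with the relation $3p_3^2=-10p_2p_4$ listed in [14].

**4.5. Remark.** Let $T$ be a curve whose Jacobian is isogenous to a power of $J$. Then $\mathrm{Pic}^0(T)\otimes\mathbb Q$ is spanned by images of $\mathrm{Pic}^0(C)$ under correspondences, so the Theorem also covers all families over $T$. A counterexample to Polishchuk's conjecture would therefore need a family parametrized by an abelian variety with a simple factor that is not isogenous to $J$.

Our argument does not reach that case. It uses that the points $a_i$ lie in a copy of $J$, which extends over $\mathcal M$ and whose cohomology is moved by the same symplectic group as that of the curve. We do not know a substitute for Prop. 3.7 when $J'$ is replaced by an arbitrary abelian variety over $K$.
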